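\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\vq}{\mathbf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vf}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}

\title{Extremality in unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of Kleinbock and Margulis on strong extremality, and Kleinbock's theorem on its inheritance, concern a fixed number of functions. We prove a version of both for an infinite sequence of analytic functions. The estimate is uniform in the number of functions, with the optimal exponent and the optimal bound for the Hausdorff dimension of the exceptional set. It follows that the transcendence type is constant on any connected analytic curve outside a set of Hausdorff dimension zero. For example, $(z,e^z)$ and $(\pi,z)$ have the least possible type, namely $3$, for all $z$ outside such a set. The proof locates an exceptional point step by step, and bounds the number of choices by the growth of the covolume of a lattice.
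\end{abstract}

\maketitle

\section{Introduction}

Boldface letters stand for vectors. We write $\Z^\infty$ for the set of integer sequences with finitely many nonzero terms, and view every $\Z^N$ as a subset of it. For a nonzero $\vq\in\Z^\infty$ put $|q_j|_+=\max(|q_j|,1)$ and
$$
\|\vq\|=\max_j|q_j|,\qquad \Pi_+(\vq)=\prod_j|q_j|_+,\qquad N(\vq)=\max\{j\mid q_j\ne0\}.
$$
Hausdorff measures are denoted by $\cH^s$, and Hausdorff dimension by $\dim$.

Let us recall the finite-dimensional theory. A point $\vy\in\R^n$ is \emph{very well approximable} if, for some $\eps>0$, the inequality $|p+\vy\vq|\le\|\vq\|^{-n-\eps}$ has infinitely many integer solutions. It is \emph{very well multiplicatively approximable} if the same holds with $\Pi_+(\vq)^{-1-\eps}$ on the right. A manifold is \emph{extremal}, resp.\ \emph{strongly extremal}, if almost none of its points has the first, resp.\ the second, property. Sprind\v zuk \cite{Sp} solved Mahler's problem by proving that the curve $(x,\dots,x^n)$ is extremal, and Bernik \cite{Be} found the dimension of the exceptional sets. Kleinbock and Margulis \cite{KM} proved the conjectures of Baker and Sprind\v zuk that this curve, and every nondegenerate manifold, is strongly extremal. Kleinbock \cite{K1} then treated degenerate manifolds. His results imply that a connected analytic manifold is (strongly) extremal as soon as one of its points is not very well (multiplicatively) approximable; see also \cite{K2}.

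In all these theorems $n$ is fixed. Transcendence theory, where Mahler's problem originated, needs lower bounds for polynomials of all degrees at once. The \emph{size} of a nonzero $P\in\Z[X_1,\dots,X_n]$ of height $H(P)$ is $t(P)=1+\deg P+\log H(P)$. A point $\vy\in\C^n$ is \emph{of type $\tau$} if there is a $C$ such that
\begin{equation}\label{type}
|P(\vy)|\ge\exp\big(-C\,t(P)^\tau\big)\quad\text{for all such }P.
\end{equation}
The infimum $\tau(\vy)\le\infty$ of these $\tau$ is the \emph{transcendence type} of $\vy$. The pigeonhole principle gives $\tau(\vy)\ge n+1$, and Chudnovsky conjectured that almost every point is of type $n+1$. Nesterenko \cite{N1} had proved this for $n=1$. The general case is due to Amoroso \cite{A2} for $\C^n$ and to Mikhailov \cite{Mi} for $\R^n$. For the exceptional set when $n=1$ see \cite{A1}. These theorems say nothing about a given proper submanifold. There, the closest earlier work is that of Gasbarri \cite{G}. He showed that on a holomorphic curve either almost all points or none have finite type, and that the former holds on a Zariski dense leaf of an algebraic foliation through an algebraic point.

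This paper develops the theory of extremal manifolds for infinitely many coordinates. Fix a connected open set $\Omega\subset\C^d$, a nonempty compact set $K\subset\Omega$, and a finite or infinite sequence $f_1,f_2,\dots$ of bounded holomorphic functions on $\Omega$. Put
$$
F_\vq=\sum_jq_jf_j,\qquad \|F\|=\sup_\Omega|F|,\qquad \|F\|_K=\max_K|F|.
$$
Our first result assumes a quantitative form of nondegeneracy.

\begin{theorem}\label{main}
Let $\beta_N\ge N+2$ be a nondecreasing sequence such that
\begin{equation}\label{nondeg}
e^{-\beta_N}\|\vq\|\le\|F_\vq\|_K\le\|F_\vq\|\le e^{\beta_N}\|\vq\|\quad\text{for all $N$ and all }\vq\in\Z^N.
\end{equation}
Let $0<s\le1$ and $\eps>0$. Then for $\cH^{d-1+s}$-almost every $\vx\in\Omega\cap\R^d$ there is $c>0$ such that, for all $N$ and all $\vq\in\Z^N$,
$$
|F_\vq(\vx)|\ge c\,\|\vq\|\,\Pi_+(\vq)^{-1/s-\eps}\exp\big(-\beta_N\log^9\beta_N\big).
$$
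\end{theorem}

For $s=1$ and a finite sequence this is the analytic case of the theorem of \cite{KM}. Now take $f_j=x^{j-1}$ for all $j$. We find that for $\cH^s$-almost every real $x$, every integer polynomial $P$ of any degree $D\ge1$ satisfies
\begin{equation}\label{baker}
|P(x)|\ge c\,H(P)\,\Pi_+(P)^{-1/s-\eps}\exp(-D\log^{10}D),
\end{equation}
where $\Pi_+(P)$ is formed from all the coefficients. This is Baker's conjecture made uniform in the degree, and it appears to be new even for $s=1$. The exponent $1/s$ cannot be lowered, by the theorem of Baker and Schmidt \cite{BS}. The example $P=x^D$ shows that the last factor is optimal up to the power of the logarithm. Other sequences satisfying \eqref{nondeg} are given in \S6.

Next we turn to inheritance. Let $U\subset\R^d$ be open and connected, and let $\vf:U\to\C^n$ be real analytic. Define $\tau(\vf)$ to be the infimum of those $\tau>0$ for which \eqref{type} holds with $|P(\vy)|$ replaced by $\|P\circ\vf\|_K$, for some compact $K\subset U$. Use the same definition when $U$ is a domain in $\C$ and $\vf$ is holomorphic.

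\begin{theorem}\label{types}
For all $\vx\in U$ outside a set of Hausdorff dimension at most $d-1$,
$$
\tau\big(\vf(\vx)\big)=\max\big(n+1,\tau(\vf)\big)=\min_{\vx'\in U}\tau\big(\vf(\vx')\big).
$$
If $\tau(\vf)<n+1$, then $\vf(\vx)$ is of type $n+1$ for all $\vx$ outside such a set. For a holomorphic curve, both statements hold outside a subset of $\C$ of Hausdorff dimension zero.
\end{theorem}

The bound $d-1$ is optimal, since points satisfying an algebraic relation have infinite type. For the identity map of $\R^n$ the theorem says that Chudnovsky's conjecture fails only on a set of dimension $n-1$. For curves we obtain the following.

\begin{corollary}\label{examples}
Each statement below holds for all $z$ outside a set of Hausdorff dimension zero.
\begin{itemize}
\item[(a)] Let $\vf$ be a Zariski dense trajectory of a polynomial vector field on $\C^n$ with algebraic coefficients, such that $\vf(0)$ is algebraic. Then $\vf(z)$ is of type $n+1$. In particular, $(z,e^z)$ is of type $3$.
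\item[(b)] Let $\vy\in\C^k$ be fixed. Then $\tau(\vy,z)=\max\big(k+2,\tau(\vy)\big)$. Moreover, $(\pi,z)$ is of type $3$.
\end{itemize}
\end{corollary}

Both theorems come from a single estimate, which requires no nondegeneracy. For $\vq$ with $\|F_\vq\|_K>0$ define
\begin{align*}
\nu(\vq)&=\#\big\{\vw\in\Z^{N(\vq)}\bigm| |w_j|\le|q_j|_+\text{ for all }j,\ \ \|F_\vw\|\le\|F_\vq\|\big\},\\
b(\vq)&=N(\vq)+\log\big(\|F_\vq\|/\|F_\vq\|_K\big),\\
L(\vq)&=\log\big(2+b(\vq)+\log\Pi_+(\vq)+\big|\log\|F_\vq\|\big|\big),\\
\Theta(\vq)&=\Pi_+(\vq)\exp\big(b(\vq)L(\vq)^9\big).
\end{align*}
Note that $\nu(\vq)\le3^{N(\vq)}\Pi_+(\vq)\le\Theta(\vq)$. Only such $\vq$ are considered in the next two statements.

\begin{theorem}\label{general}
Let $0<s\le1$ and $\eps>0$, and let $E$ be the set of $\vx\in\Omega$ for which
\begin{equation}\label{small}
|F_\vq(\vx)|\le\|F_\vq\|\,\nu(\vq)^{-1/s}\,\Theta(\vq)^{-\eps}
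\end{equation}
holds for infinitely many $\vq\in\Z^\infty$. Then $\dim(E\cap\R^d)<d-1+s$. If $d=1$, then also $\dim E<2s$.
\end{theorem}

This is the bound that the Borel--Cantelli Lemma would give if all the $F_\vq$ were linear. In fact they may have zeros of order comparable to $b(\vq)$. Estimating them one at a time would put a factor of that size into the exponent of $\nu(\vq)$.

\begin{corollary}\label{inherit}
Suppose that the $f_j$ are real on $\Omega\cap\R^d$. Take any $\vx_0\in\Omega\cap\R^d$, and let $\psi(\vq)$ be the minimum of $|F_\vw(\vx_0)|$ over the nonzero $\vw\in\Z^{N(\vq)}$ with $|w_j|\le2|q_j|_+$ for all $j$. Then for every $\eps>0$ and almost every $\vx\in\Omega\cap\R^d$ one has $|F_\vq(\vx)|\ge\psi(\vq)\Theta(\vq)^{-\eps}$ for all but finitely many $\vq$.
\end{corollary}

Thus a lower bound at one point passes to almost all points. For finite sequences this recovers the analytic case of Theorems 1.2 and 1.4 of \cite{K1}.

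As in \cite{KM,K1}, the proof follows subgroups of $\Z^N$ and their covolumes. It does not use the nondivergence estimate of those papers, whose exponent deteriorates as $N$ grows. In \S2 we show that, away from a few special points, a space of polynomials which contains one rapidly vanishing element also contains many slowly vanishing ones. The tools there are classical: the associated curves of \cite{WW}, and the use of Wronskians to control zeros as in \cite{VP}. In \S3 we describe a point by a sequence of approximations and attach a lattice to each of them. When there are many choices for the next approximation, the lattice either loses rank or gains covolume. This gives a covering estimate in \S4. Theorem \ref{general} is proved in \S5 and its consequences in \S6. The last section contains remarks and open questions.

\section{Polynomials and osculating flags}

In \S\S2--4, $M$ is a sufficiently large integer, and $\cP_M$ is the space of complex polynomials in one variable of degree at most $M$. If $F(z)=\sum a_k(z-x)^k$ is holomorphic near the disc $|z-x|\le r$, let
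$$
\|F\|_{x,r}=\Big(\sum_k|a_k|^2r^{2k}\Big)^{1/2}.
$$
This is the $L^2$ norm of $F$ for the probability measure on the circle $|z-x|=r$.

\begin{lemma}\label{norms}
Let $F\ne0$ and $0<r\le R$. Then:
\begin{itemize}
\item[\rm[2.1-i]] $\log\|F\|_{x,r}$ is a convex nondecreasing function of $\log r$;
\item[\rm[2.1-ii]] $\|F\|_{x,r}^2\le|F(x)|^2+(r/R)^2\|F\|_{x,R}^2$;
\item[\rm[2.1-iii]] if $F\in\cP_M$, then $\|F\|_{x,R}\le(R/r)^M\|F\|_{x,r}$, and $\|F\|_{x',r}\le e\|F\|_{x,r}$ whenever $|x'-x|\le r/M$.
\end{itemize}
\end{lemma}

\begin{proof}
The last assertion follows from Taylor's formula and $\|F'\|_{x,r}\le(M/r)\|F\|_{x,r}$. The others are immediate from the definition.
\end{proof}

\begin{lemma}\label{frenet}
Let $\vw\mapsto F_\vw$ be a nonzero linear map from a finite-dimensional Hermitian space $W$ to $\cP_M$, and let $p$ be its rank. There is a nonempty set $Z\subset\C$ of at most $M^6$ points with the following property. For every $x\notin Z$ there are orthonormal linear functionals $\xi_0,\dots,\xi_{p-1}$ on $W$ and positive numbers $\gamma_0,\dots,\gamma_{p-1}$ such that, whenever $0<r\le M^{-5}\dist(x,Z)$, the sequence $\gamma_kr^k$ is nonincreasing and
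\begin{equation}\label{normal}
\tfrac12\Big(\sum_k|\xi_k(\vw)|^2\gamma_k^2r^{2k}\Big)^{1/2}\le\|F_\vw\|_{x,r}\le2\Big(\sum_k|\xi_k(\vw)|^2\gamma_k^2r^{2k}\Big)^{1/2}
\end{equation}
for all $\vw\in W$.
\end{lemma}

\begin{proof}
In orthonormal coordinates write $F_\vw=\sum w_jg_j$, and let $G$ be the vector polynomial with components $g_j$. Its values span a space of dimension $p\le M+1$. For $0\le k<p$ put
$$
G_k=G\wedge G'\wedge\dots\wedge G^{(k)},
$$
and put $G_{-1}=1$. By the Wronskian criterion $G_k\not\equiv0$. Its degree is at most $2M^2$. Hence, in an orthonormal basis of the span of its coefficients, it has at most $2M^2+1$ coordinates, each a nonzero polynomial. Let $Z$ consist of $0$ and the roots of all these coordinates, for all $k$. Then $\#Z\le M^6$. Taking logarithmic derivatives of the coordinates, we get
$$
|G_k'(z)|\le\frac{2M^2}{\dist(z,Z)}\,|G_k(z)|,
$$
where $|\cdot|$ is the Hermitian norm.

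Fix $x\notin Z$, put $R_0=M^{-4}\dist(x,Z)$, and let $D$ be the disc $|z-x|\le R_0$. On $D$ we have
\begin{equation}\label{logder}
|G_k'|\le3M^{-2}R_0^{-1}|G_k|.
\end{equation}
Let $O_k(z)$ be the span of $G(z),\dots,G^{(k-1)}(z)$, with $O_0=\{0\}$, and put
$$
c_k(z)=\dist\big(G^{(k)}(z),O_k(z)\big)=|G_k(z)|/|G_{k-1}(z)|.
$$
By \eqref{logder},
\begin{equation}\label{slow}
|\log c_k(z)-\log c_k(x)|\le6M^{-2}\quad\text{for }z\in D.
\end{equation}
Since $G_k'=G_{k-1}\wedge G^{(k+1)}$, we also have $|G_k'|\ge|G_{k-1}|c_{k+1}$ when $k+1<p$. So \eqref{logder} gives $c_{k+1}R_0\le c_k$. With $\gamma_k=c_k(x)/k!$, the sequence $\gamma_kr^k$ is therefore nonincreasing for $r\le R_0$.

Now fix $y\in D$ and consider the Lipschitz functions $h_k(z)=\dist\big(G(y),O_k(z)\big)$ on $D$. We have $h_0\equiv c_0(y)$, and $h_k(y)=0$ for $k\ge1$. Let $1\le k<p$, and let $u=\sum_{j<k}\alpha_jG^{(j)}(z)$ be the orthogonal projection of $G(y)$ to $O_k(z)$. Then
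$$
|\alpha_{k-1}|\,c_{k-1}(z)=\dist\big(u,O_{k-1}(z)\big)\le h_{k-1}(z).
$$
Write $\sum_{j<k}\alpha_jG^{(j+1)}(z)=\sum_{j<k}\alpha_j'G^{(j)}(z)+u'$ with $u'\perp O_k(z)$, so that $|u'|=|\alpha_{k-1}|c_k(z)$. For small $\zeta$ the vector $\sum_{j<k}(\alpha_j-\zeta\alpha_j')G^{(j)}(z+\zeta)$ lies in $O_k(z+\zeta)$ and equals $u+\zeta u'+O(|\zeta|^2)$. Consequently
$$
h_k(z+\zeta)\le h_k(z)+|\zeta|\,\frac{c_k(z)}{c_{k-1}(z)}\,h_{k-1}(z)+O(|\zeta|^2).
$$
Integrate this along the segment from $y$ to $x$. By \eqref{slow} and induction on $k$, on this segment
$$
h_k(z)\le e^{12(k+1)/M^2}\gamma_k|z-y|^k.
$$
In particular $h_k(x)\le2\gamma_k|y-x|^k$.

Let $e_0,\dots,e_{p-1}$ be the Gram--Schmidt orthonormalization of $G(x),\dots,G^{(p-1)}(x)$. The $e_k$-coordinate of $G(y)$ is a polynomial in $y$ whose expansion at $x$ begins with $\gamma_k(y-x)^k$. Its modulus is at most $\dist\big(G(y),O_k(x)\big)$. Hence
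$$
G(y)=\sum_{k<p}\gamma_k(y-x)^k\phi_k(y)\,e_k,\qquad \phi_k(x)=1,\quad|\phi_k|\le2\text{ on }D.
$$
Put $\xi_k(\vw)=\sum_jw_j(e_k)_j$, and let $r\le R_0/M$. By Schwarz's Lemma $|\phi_k(y)-1|\le3/M$ for $|y-x|\le r$. So $F_\vw$ differs from $\sum_k\xi_k(\vw)\gamma_k(y-x)^k$, in the norm $\|\cdot\|_{x,r}$, by at most
$$
\frac3M\sum_k|\xi_k(\vw)|\gamma_kr^k\le\frac{3\sqrt{M+1}}M\Big(\sum_k|\xi_k(\vw)|^2\gamma_k^2r^{2k}\Big)^{1/2}.
$$
This proves \eqref{normal}.
\end{proof}

\begin{corollary}\label{many}
In the notation of Lemma \ref{frenet}, let $r,t>0$ and $e^tr\le M^{-5}\dist(x,Z)$. Suppose that some $\vv\in W$ with $|\vv|\le1$ satisfies
$$
\|F_\vv\|_{x,e^tr}\ge e^{mt}\|F_\vv\|_{x,r}>0.
$$
Then for every integer $j\ge0$ with $e^{(m-j)t}\ge8$ there is a subspace of $W$ of dimension $j+1$ on which
$$
\|F_\vw\|_{x,r}\ge\tfrac18\,e^{(m-j)t}\,\|F_\vv\|_{x,r}\,|\vw|.
$$
\end{corollary}

\begin{proof}
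Put $\gamma_k=0$ for $k\ge p$. Apply \eqref{normal} at the radii $e^tr$ and $r$, separating the terms with $k<j$ from the others. This gives
$$
e^{mt}\|F_\vv\|_{x,r}\le\|F_\vv\|_{x,e^tr}\le4e^{jt}\|F_\vv\|_{x,r}+2e^{jt}\gamma_jr^j.
$$
Thus $\gamma_jr^j\ge\frac14e^{(m-j)t}\|F_\vv\|_{x,r}$, and in particular $j<p$. On the orthogonal complement of the common kernel of $\xi_0,\dots,\xi_j$ we have $\|F_\vw\|_{x,r}\ge\frac12\gamma_jr^j|\vw|$, again by \eqref{normal}.
\end{proof}

\section{Small values and lattices}

By a \emph{body} we mean a compact convex symmetric neighborhood of $0$ in $\R^N$. We write $\#\cB$ for the number of integer points in a body $\cB$. For $R>0$ the set $R\cB$ can be covered by $(4R+1)^N$ translates of $\frac12\cB$, whence
\begin{equation}\label{dilate}
\#(R\cB)\le(4R+1)^N\,\#\cB.
\end{equation}

Let $\F$ be $\R$ or $\C$, let $\kappa=\dim_\R\F$, and let $\mathcal O$ be $\Z$ or $\Z[\sqrt{-1}]$ accordingly. Put
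$$
\lambda=\log M,\qquad\Delta=\lceil\lambda^4\rceil,\qquad r_i=e^{-i\Delta}.
$$
In this section and the next, $N\le M$ and $f_1,\dots,f_N\in\cP_M$ are fixed, and $F_\vw=\sum w_jf_j$ for $\vw\in\C^N$.

Let $\cB$ be a body. Consider a pair $(x,\vq)$ with
\begin{equation}\label{pair}
x\in\F,\quad|x|\le1,\qquad\vq\in\Z^N\cap\cB,\qquad1\le\|F_\vq\|_{x,r_1}\le e^M.
\end{equation}
Its \emph{slopes} are the numbers
$$
m_i=\frac1\Delta\log\frac{\|F_\vq\|_{x,r_i}}{\|F_\vq\|_{x,r_{i+1}}},\qquad i\ge1.
$$
One may think of $m_i$ as the order of vanishing of $F_\vq$ at $x$, seen at the scale $r_i$. By Lemma \ref{norms} we have $M\ge m_1\ge m_2\ge\dots\ge0$, and
\begin{equation}\label{convex}
\|F_\vq\|_{x,e^tr_i}\ge e^{m_it}\|F_\vq\|_{x,r_i}\quad\text{for }t\ge0.
\end{equation}

We now attach a sequence of lattices to the pair. By John's theorem there is a Euclidean norm $|\cdot|_0$ on $\R^N$ with
$$
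\cB\subset\{\vw\mid|\vw|_0\le1/2\}\subset\sqrt N\,\cB.
$$
Fix one such norm for each body. Put $x_0=0$. For $1\le i\le M$ choose $x_i\in(r_i/M)\mathcal O$ with $|x-x_i|\le r_i/M$, and let $A_i$ be the least integer power of $e$ with $A_i\ge\|F_\vq\|_{x,r_i}$. Define Euclidean norms on $\R^N$ by
\begin{equation}\label{recursion}
|\vw|_i^2=|\vw|_{i-1}^2+\Big(\frac{\|F_\vw\|_{x_i,r_i}}{MA_i}\Big)^2.
\end{equation}
By [2.1-iii], $|\vq|_i^2\le\frac14+ie^2M^{-2}\le1$.

Let $W_i$ be the real span of $\{\vw\in\Z^N\mid|\vw|_i\le1\}$. These spaces decrease with $i$, and all contain $\vq$. Let $V_i$ be the covolume of $\Gamma_i=W_i\cap\Z^N$ in $(W_i,|\cdot|_i)$, and put $\ell_i=\dim W_{i-1}-\dim W_i$. Then
\begin{equation}\label{trivial}
V_i\le1\qquad\text{and}\qquad\sum_i\ell_i\le N,
\end{equation}
the first by Hadamard's inequality.

Give $W_{i-1}\otimes\C$ the Hermitian extension of $|\cdot|_{i-1}$, and let $Z_i$ be the set provided by Lemma \ref{frenet} for this space. Here again one choice is fixed for each Hermitian space. Let $t_i$ be the largest integer in $[1,\Delta]$ such that
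$$
e^{t_i}r_i\le M^{-5}\dist(x,Z_i),
$$
and let $t_i=0$ if there is none. We call $(x_i,A_i,t_i)_{1\le i\le k}$ the \emph{code} of length $k$ of the pair.

The next two lemmas show that the $t_i$ control both the number of codes and the growth of the covolumes.

\begin{lemma}\label{codes}
Fix $\cB$, $k\le M$ and $u\ge0$. The pairs \eqref{pair} have at most $M^{23k}e^{\kappa u}$ different codes of length $k$ with $t_1+\dots+t_k\le u$.
\end{lemma}

\begin{proof}
We have $-M^2\Delta\le\log A_i\le M$ by [2.1-iii]. So there are at most $M^{4k}$ possibilities for all the $A_i$ and $t_i$ together. Fix them. Then $x_1,\dots,x_{i-1}$ determine $|\cdot|_{i-1}$, and hence $Z_i$.

If $t_i=\Delta$, then $x_i$ is within $2r_{i-1}=2e^{t_i}r_i$ of $x_{i-1}$. If $t_i<\Delta$, then by the maximality of $t_i$ the point $x_i$ is within $4M^5e^{t_i}r_i$ of $Z_i$. In either case there are at most $M^6(9M^6e^{t_i})^\kappa\le M^{19}e^{\kappa t_i}$ choices for $x_i$.
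\end{proof}

\begin{lemma}\label{key}
For every pair \eqref{pair} and every $k\le M$,
\begin{equation}\label{budget}
\sum_{i=1}^k\ \sum_{j\ge\ell_i}\max\big(0,\ (m_i-j)t_i-2\lambda\big)\le\log\#\cB+2N\lambda.
\end{equation}
\end{lemma}

\begin{proof}
We first show that the inner sum is at most $\log(V_i/V_{i-1})$.

Let $V'$ be the covolume of $\Gamma_i$ for the norm $|\cdot|_{i-1}$. The space $W_{i-1}$ is spanned by $W_i$ and $\ell_i$ integer vectors with $|\vw|_{i-1}\le1$. Together with $\Gamma_i$ these vectors generate a subgroup of finite index in $\Gamma_{i-1}$, of covolume at most $V'$. Therefore $V_{i-1}\le V'$.

Let $S$ be the matrix of the Hermitian form $\|F_\vw\|^2_{x_i,r_i}/(MA_i)^2$ on $W_i\otimes\C$, in a basis of $W_i$ orthonormal for $|\cdot|_{i-1}$. By \eqref{recursion} and the concavity of $\log\det$,
$$
(V_i/V')^2=\det\big(I+\tfrac12(S+\bar S)\big)\ge\det(I+S).
$$
Take $j\ge\ell_i$ with $(m_i-j)t_i>2\lambda$. Then $t_i>0$. By \eqref{convex}, Corollary \ref{many} applies to $W_{i-1}\otimes\C$ with $\vv=\vq$, $r=r_i$, $t=t_i$ and $m=m_i$. Using [2.1-iii] we obtain a subspace of dimension $j+1$ on which
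$$
\frac{\|F_\vw\|_{x_i,r_i}}{MA_i}\ge\frac{\|F_\vw\|_{x,r_i}}{e^2M\|F_\vq\|_{x,r_i}}\ge M^{-2}e^{(m_i-j)t_i}|\vw|_{i-1}.
$$
It meets $W_i\otimes\C$ in dimension at least $j+1-\ell_i$. So the $(j+1-\ell_i)$th largest eigenvalue of $S$ is at least $M^{-4}e^{2(m_i-j)t_i}$. Multiplying over all such $j$ proves the claim.

Since $V_k\le1$, the left side of \eqref{budget} is at most $\log(1/V_0)$. The ball of radius $1/2$ in $(W_0,|\cdot|_0)$ has volume at least $N^{-N/2}$. Some translate of it therefore contains at least $N^{-N/2}/V_0$ points of $\Gamma_0$. Their differences lie in $2\sqrt N\,\cB$. By \eqref{dilate},
$$
1/V_0\le N^{N/2}(8\sqrt N+1)^N\,\#\cB\le M^{2N}\,\#\cB.\qedhere
$$
\end{proof}

\section{A covering estimate}

\begin{proposition}\label{cover}
For every $0<\delta<1$ the following holds when $M\ge M_0(\delta)$. Let $0<s\le1$ and $N\lambda^8\le T\le M$, and let $\cC$ be a closed convex symmetric neighborhood of $0$ in $\R^N$. Let $X$ be the set of $x\in\F$, $|x|\le1$, for which some $\vq\in\Z^N\cap\cC$ satisfies:
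\begin{itemize}
\item[\rm[4.1-i]] $\log\Pi_+(\vq)\le T/\delta$;
\item[\rm[4.1-ii]] $\#\{\vw\in\Z^N\cap\cC\mid|w_j|\le|q_j|_+\text{ for all }j\}\le e^{sT}$;
\item[\rm[4.1-iii]] $|F_\vq(x)|\le e^{-T}$ and $1\le\|F_\vq\|_{x,r_1}\le e^M$.
\end{itemize}
Then $X$ can be covered by discs whose radii $\rho_\alpha$ satisfy $\sum_\alpha\rho_\alpha^{\kappa(s+\delta)}\le e^{-\delta\Delta/4}$.
\end{proposition}

To use \S3 we must specify a body containing $\vq$, and the number of candidates is exponential in $N$. This is too many if $F_\vq$ vanishes to a high order $m$, because then $x$ has to be covered by a comparatively large disc. In that case we record only the very large coordinates of $\vq$. The body becomes bigger, but this is offset by the inner sum in \eqref{budget}, which is quadratic in $m$.

\begin{proof}
Implied constants depend only on $\delta$. Take $x\in X$ and a corresponding $\vq$, and put $k_0=\lceil T/\Delta\rceil\le M$. By [2.1-ii] and [4.1-iii], $\|F_\vq\|_{x,r_{k_0+1}}\le\sqrt2\,e^{-T}\|F_\vq\|_{x,r_1}$. Hence
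\begin{equation}\label{drop}
\Delta\sum_{i\le k_0}m_i\ge T-1.
\end{equation}

For an integer $h\ge0$ let $Q_j$ be the least integer power of $e$ with $Q_j\ge\max(|q_j|,e^h)$, and put
$$
\cB_h=\{\vw\in\cC\mid|w_j|\le Q_j\text{ for all }j\}.
$$
This body contains $\vq$. Since $Q_j\le e^{h+1}|q_j|_+$, it follows from \eqref{dilate} and [4.1-ii] that
\begin{equation}\label{size}
\log\#\cB_h\le sT+N(h+3).
\end{equation}
The body is determined by $h$ and by the pairs $(j,Q_j)$ with $|q_j|>e^h$. If $h$ is given and there are at most $J$ such pairs, then by [4.1-i] there are at most $M^{3J}$ possible bodies.

\smallskip
\emph{Case 1: for some $k\le k_0$ we have $m_k\ge\lambda^3$ and $k\Delta m_k\ge T/\lambda^2$.}

Put $m=m_k$ and $h=\lceil m\Delta\rceil\le M^2$, and run the construction of \S3 with $\cB=\cB_h$. By [4.1-i], at most $T/(\delta m\Delta)\le k\lambda^2/\delta$ coordinates of $\vq$ exceed $e^h$ in absolute value. So for a given $k$ the number of possible bodies is $\exp O(k\lambda^3)=\exp O(k\Delta/\lambda)$.

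By \eqref{trivial}, at most $4N/m$ indices $i\le k$ have $\ell_i>m/4$. They contribute at most $4N\Delta/m$ to $\sum t_i$. For every other $i\le k$ we use the integers $j\in[m/4,m/2]$, of which there are at least $m/5$. As $m_i\ge m$, the inner sum in \eqref{budget} is at least $\frac m5\big(\frac12mt_i-2\lambda\big)$. By \eqref{size}, the right side of \eqref{budget} is $O(T+Nm\Delta)$. Therefore
$$
\sum_{i\le k}t_i=O\Big(\frac T{m^2}+\frac{N\Delta}m+k\Big)=O(k\Delta/\lambda).
$$
In the last step we used $T/m\le k\Delta\lambda^2$, $m\ge\lambda^3$ and $N\Delta=O(T/\lambda^4)$. By Lemma \ref{codes}, for a given $k$ this case produces at most $\exp O(k\Delta/\lambda)$ points $x_k$.

\smallskip
\emph{Case 2: for every $i\le k_0$ either $m_i<\lambda^3$ or $\Delta m_i<T/(i\lambda^2)$.}

Put $\mu_i=\min(m_i,\lambda^3)$ for $i\le k_0$, and $\mu_{k_0+1}=0$. This sequence is nonincreasing. Since $\sum_{i\le k_0}1/i\le1+\lambda$, inequality \eqref{drop} gives
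\begin{equation}\label{lower}
\Delta\sum_{i\le k_0}\mu_i\ge T-O(T/\lambda).
\end{equation}
Run the construction with $\cB=\cB_0$, which is one of at most $e^{3N\lambda}$ bodies. At most $N$ indices have $\ell_i>0$, and for them we use $\mu_it_i\le\lambda^3\Delta$. For the others we use the term $j=0$ of \eqref{budget}. With \eqref{size} this yields
\begin{equation}\label{upper}
\sum_{i\le k_0}\mu_it_i\le N\lambda^3\Delta+2\lambda k_0+sT+3N+2N\lambda=sT+O(T/\lambda).
\end{equation}

We claim that for some $k$ with $1\le k\le k_0$,
\begin{equation}\label{stop}
3N\lambda+\sum_{i\le k}t_i\le(s+\delta/2)\,k\Delta.
\end{equation}
If not, multiply the opposite inequalities by $\mu_k-\mu_{k+1}\ge0$ and add them. The result is
$$
3N\lambda\mu_1+\sum_{i\le k_0}\mu_it_i\ge(s+\delta/2)\,\Delta\sum_{i\le k_0}\mu_i.
$$
Since $3N\lambda\mu_1=O(T/\lambda)$, this contradicts \eqref{lower} and \eqref{upper} for large $M$. By \eqref{stop} and Lemma \ref{codes}, for a given $k$ this case produces at most $M^{23k}e^{\kappa(s+\delta/2)k\Delta}$ points $x_k$, all the bodies included.

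\smallskip
In both cases $|x-x_k|\le r_k$. The discs of radius $r_k$ about the points found above thus cover $X$, and for large $M$
$$
\sum_\alpha\rho_\alpha^{\kappa(s+\delta)}\le\sum_{k\ge1}\exp\Big(-\frac{\kappa\delta}2k\Delta+O(k\Delta/\lambda)\Big)\le e^{-\delta\Delta/4}.\qedhere
$$
\end{proof}

\section{Analytic functions of several variables}

We return to the setting of Theorem \ref{general}. Fix $s$ and $\eps$, and put
$$
s_1=(1/s+\eps/4)^{-1}<s.
$$
We first treat one line at a time.

\begin{lemma}\label{line}
Let $\phi:\C\to\C^d$ be a nonconstant affine map sending the disc $|z|\le4$ into $\Omega$. Let $E_\phi$ be the set of $x\in\F$, $|x|\le1$, with the following property: for some $C$, infinitely many $\vq$ satisfy both \eqref{small} at the point $\phi(x)$ and
\begin{equation}\label{notsmall}
\max_{|z|\le1}\big|F_\vq(\phi(z))\big|\ge e^{-Cb(\vq)}\|F_\vq\|.
\end{equation}
Then $\dim E_\phi\le\kappa s_1$.
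\end{lemma}

\begin{proof}
Fix $0<\delta<\min(1,\eps/2)$. Let $x\in E_\phi$, let $\vq$ be one of the corresponding vectors, and drop $\vq$ from the notation $N,\nu,b,L,\Theta$. Only finitely many vectors have $L$ below a given bound, so we may assume that $L$ is large in terms of $C,s,\eps,\delta$. Define the integers
\begin{gather*}
M=\lceil e^{2L}\rceil,\qquad T=\big\lceil\tfrac1s\log\nu+\tfrac\eps2\log\Theta\big\rceil,\\
a=\big\lfloor\log\|F_\vq\|\big\rfloor,\qquad a'=\big\lfloor\log\|F_\vq\|-bL^5\big\rfloor-1.
\end{gather*}
The numbers $N,T,a,a'$ are all $O(e^LL^9)=o(M)$. Also $T\ge\frac\eps2NL^9\ge N\lambda^8$.

Let $\tilde f_j$ be $e^{-a'}$ times the Taylor polynomial of degree $M$ of $f_j\circ\phi$ at $0$. Put $\tilde F_\vq=\sum q_j\tilde f_j$ and
$$
\cC=\{\vw\in\R^N\mid\|F_\vw\|\le e^{a+1}\}.
$$
We check that $x$ belongs to the set $X$ of Proposition \ref{cover} for the polynomials $\tilde f_j$, with $s_1$ in place of $s$.

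Clearly $\vq\in\cC$, and [4.1-i] holds because $\log\Pi_+(\vq)\le2T/\eps$. By \eqref{dilate} the number in [4.1-ii] is at most $e^{3N}\nu$. Since $\nu\le\Theta$, we have $T\ge s_1^{-1}\log\nu+\frac\eps4NL^9$, so this number is at most $e^{s_1T}$.

Let $F=F_\vq\circ\phi$. We have $\|F\|_{x,3}\le\|F_\vq\|$. By \eqref{notsmall} and the Cauchy--Schwarz inequality, $\|F\|_{x,5/2}\ge\frac35e^{-Cb}\|F_\vq\|$. So the function in [2.1-i] has slope $O(b)$ at all radii below $5/2$. As $\Delta=O(L^4)$, it follows that
$$
\|F\|_{x,r_1}\ge e^{-bL^5}\|F_\vq\|.
$$
On the other hand, \eqref{small} gives
$$
|F(x)|\le\|F_\vq\|\exp\big(1-T-\tfrac\eps2bL^9\big).
$$
By Cauchy's estimates, $F$ differs from $e^{a'}\tilde F_\vq$ by at most $2^{-M}\|F_\vq\|$ on the disc $|z|\le2$. Finally, $e^{-a'}\|F_\vq\|$ lies between $e^{bL^5+1}$ and $e^{bL^5+2}$. Together these give [4.1-iii] for $\tilde F_\vq$.

The set $X$ just used depends only on $M,N,T,a,a'$. For a given $M$ there are at most $(2M+1)^4$ such sets, and each point of $E_\phi$ lies in one of them for infinitely many $M$. The series $\sum_M(2M+1)^4\exp(-\frac\delta4\log^4M)$ converges. By Proposition \ref{cover}, $\cH^{\kappa(s_1+\delta)}(E_\phi)=0$. Now let $\delta\to0$.
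\end{proof}

The next lemma shows that \eqref{notsmall} holds on most lines.

\begin{lemma}\label{psh}
Let $\vq_1,\vq_2,\dots$ satisfy $\|F_{\vq_k}\|_K>0$, and put
$$
u_k=\frac1{b(\vq_k)}\log\frac{|F_{\vq_k}|}{\|F_{\vq_k}\|}.
$$
Then the set of points of $\Omega$ at which $u_k\to-\infty$ meets every translate of $\R^d$ in a null set.
\end{lemma}

\begin{proof}
The $u_k$ are plurisubharmonic and nonpositive, and $\max_Ku_k\ge-1$. Hence they are bounded in $L^1_{\rm loc}(\Omega)$, by \cite[Theorem 4.1.9]{Ho}. Suppose the lemma is false. By Egorov's theorem, after passing to a subsequence, $u_k\le-2^k$ on a fixed subset of positive measure of a translate of $\R^d$. The function $\sum2^{-k}u_k$ is plurisubharmonic, locally integrable, and equal to $-\infty$ on that subset. This is impossible, because subsets of $\R^d$ of positive measure are not pluripolar.
\end{proof}

We also need the slicing theorem of Marstrand and Mattila \cite[Theorems 9.7 and 10.7]{Ma}. Let $d\ge2$ and $d-1<\sigma<d$, and let $\mu$ be a compactly supported measure on $\R^d$ of finite $\sigma$-energy. Then for almost every direction, $\mu$ is an integral of measures on the lines of that direction, almost all of which have finite $(\sigma-d+1)$-energy.

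\begin{proof}[Proof of Theorem \ref{general}]
First let $d=1$, and let $\phi$ be a map $z\mapsto a+\rho z$, $\rho>0$, as in Lemma \ref{line}. Suppose that $x\in\F$, $|x|\le1$ and $\phi(x)\in E$. Apply Lemma \ref{psh} to the solutions of \eqref{small} at $\phi(x)$. At some point of $\phi([-1,1])$ the $u_k$ do not tend to $-\infty$, so $x\in E_\phi$. Countably many such maps give $\dim E\le2s_1$. Taking $a$ real and $\F=\R$, we get $\dim(E\cap\R)\le s_1$.

Now let $d\ge2$ and $\F=\R$. Let $B\subset\R^d$ be an open ball of radius $\rho$ such that the concentric complex ball of radius $6\rho$ lies in $\Omega$. It suffices to show that $\dim(E\cap B)\le d-1+s_1$. Parametrize each line meeting $B$ by $\phi(z)=\mathbf a+z\rho\,\mathbf e$, where $\mathbf e$ is its unit direction vector and $\mathbf a$ is the midpoint of its chord. Call $(\vx,\mathbf e)$ \emph{good} if $\vx\in\phi(E_\phi)$ for the line through $\vx$ with direction $\mathbf e$. The good pairs form a Borel set.

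Let $\vx\in E\cap B$, and apply Lemma \ref{psh} to the solutions of \eqref{small} at $\vx$. Using polar coordinates about $\vx$, we see that almost every chord through $\vx$ contains a point where $u_k\not\to-\infty$. So $(\vx,\mathbf e)$ is good for almost every $\mathbf e$.

Suppose that $\dim(E\cap B)>\sigma>d-1+s_1$. The set $E$ is Borel, so by Frostman's lemma a compact subset of $E\cap B$ carries a probability measure $\mu$ of finite $\sigma$-energy. By Fubini's theorem, for almost every $\mathbf e$ the pair $(\vx,\mathbf e)$ is good for $\mu$-almost every $\vx$. By the slicing theorem, some set $\phi(E_\phi)$ then carries a nonzero measure of finite $(\sigma-d+1)$-energy. Its dimension is at least $\sigma-d+1>s_1$, contrary to Lemma \ref{line}.
\end{proof}

\section{Strong extremality and transcendence types}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\vq\ne0$ and $N=N(\vq)$. Write $\beta=\beta_N$ and $\Pi=\Pi_+(\vq)$. By \eqref{nondeg}, $b(\vq)\le3\beta$ and $\big|\log\|F_\vq\|\big|\le\beta+\log\Pi$. Treating the cases $\log\Pi\le\beta^2$ and $\log\Pi>\beta^2$ separately, we find an absolute constant $C$ with
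$$
b(\vq)L(\vq)^9\le3\beta\log^9(5\beta+2\log\Pi)\le\log\Pi+C\beta\log^9\beta.
$$
Apply Theorem \ref{general} with $\min\big(\eps/2,1/(2C)\big)$ in place of $\eps$. For $\cH^{d-1+s}$-almost every $\vx$ and all but finitely many $\vq$ we get
$$
|F_\vq(\vx)|>e^{-\beta}\|\vq\|\,(3^\beta\Pi)^{-1/s}\,\Pi^{-\eps}\exp\big(-\tfrac12\beta\log^9\beta\big).
$$
This implies the required bound for these $\vq$. None of the remaining $F_\vq$ vanishes at $\vx$, since otherwise all multiples of $\vq$ would violate the inequality. They are therefore covered by decreasing $c$.
\end{proof}

Here are three sequences satisfying \eqref{nondeg}. In each of them $\Omega$ is any bounded domain containing $K$ on which the functions are defined.

\begin{itemize}
\item The monomials in $d$ variables, ordered by degree. If $K$ is the unit polydisc, Cauchy's estimates allow $\beta_N=O(N)$. For $d=1$ this gives \eqref{baker}.
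\item The monomials in $z$ and $e^z$, ordered by degree, with $K$ the unit disc. Coman and Poletsky \cite{CP} proved that a polynomial $P$ of degree $D$ is bounded on the unit bidisc by $\exp\big(\frac12D^2\log D+O(D^2)\big)\|P(z,e^z)\|_K$. So one can take $\beta_N=O(N\log2N)$.
\item The Klein--Gordon frequencies $f_j=\sqrt{j^2+z}$, with $\operatorname{Re}z>-1$ and $K=\{|z|\le1/2\}$. The $k$th Taylor coefficient of $F_\vq$ at $0$ is $\binom{1/2}k\sum_jq_jj^{1-2k}$. The nodes $j^{-2}$, $j\le N$, are $N^{-3}$-separated, so Lagrange interpolation gives $\beta_N=O(N\log2N)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{types}]
Every $\vx$ satisfies $\tau(\vf(\vx))\ge\max(n+1,\tau(\vf))$, since one may take $K=\{\vx\}$ in the definition of $\tau(\vf)$. So we may assume that $\tau(\vf)<\infty$. Take $\tau>\max(n,\tau(\vf))$ and a corresponding compact set $K$. The set $U$ is covered by countably many complex domains $\Omega\supset K$ on which $\vf$ is holomorphic and bounded. Fix one of them.

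Order the monomials in $n$ variables by degree, and let $f_j$ be the $j$th monomial composed with $\vf$. If $\vq$ is the vector of coefficients of $P$ and $t=t(P)$, then $F_\vq=P\circ\vf$ and
$$
N(\vq)\le t^n,\qquad\log\Pi_+(\vq)\le t^{n+1},\qquad-Ct^\tau\le\log\|F_\vq\|_K\le\log\|F_\vq\|\le Ct.
$$
Hence $\log\nu(\vq)=O(t^{n+1})$, $b(\vq)=O(t^\tau)$ and $L(\vq)=O(\log2t)$. Apply Theorem \ref{general} with $\eps=1$, and treat the finitely many exceptions as in the previous proof. For all $\vx$ outside a set of dimension less than $d-1+s$ there is a constant $C(\vx)$ such that
\begin{equation}\label{measure}
-\log\big|P(\vf(\vx))\big|\le C(\vx)\big(t^{n+1}+t^\tau\log^92t\big)\quad\text{for all }P\ne0.
\end{equation}
This property does not involve $s$. So it fails only on a set of dimension at most $d-1$. For a holomorphic curve the bound $2s$ gives dimension $0$.

If $\tau(\vf)<n+1$, choose $\tau<n+1$; then \eqref{measure} says that $\vf(\vx)$ is of type $n+1$. Otherwise let $\tau$ decrease to $\tau(\vf)$ along a sequence.
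\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(a) We bound $\tau(\vf)$ by a multiplicity estimate, as in \cite{G}. Let $\xi$ be the vector field, and let $P\ne0$ have size $t$. By the theorem of Nesterenko \cite{N2} (see also \cite[\S1.1]{Bi}), the order $k$ of vanishing of $P\circ\vf$ at $0$ is $O(t^n)$. The number
$$
(P\circ\vf)^{(k)}(0)=(\xi^kP)\big(\vf(0)\big)
$$
is a nonzero element of a fixed number field. Its denominator and its conjugates are at most $\exp O(t^n\log2t)$. By Liouville's inequality and Cauchy's estimate, $\|P\circ\vf\|_K\ge\exp\big(-O(t^n\log2t)\big)$ for a small disc $K$ about $0$. Thus $\tau(\vf)\le n$, and Theorem \ref{types} applies.

(b) Take $\vf(z)=(\vy,z)$, and let $K$ be the unit disc. The norm $\|P(\vy,\cdot)\|_K$ is at least the modulus of each coefficient of $P(\vy,\cdot)$. These coefficients are integer polynomials in $\vy$ of size at most $t(P)$, so $\tau(\vf)\le\tau(\vy)$. Polynomials not involving $z$ give the reverse inequality. Finally, $\tau(\pi)=2$ by Fel$'$dman's transcendence measure, see \cite{Wa}.
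\end{proof}

\begin{proof}[Proof of Corollary \ref{inherit}]
For the vectors $\vw$ counted by $\nu(\vq)$, the numbers $F_\vw(\vx_0)$ are $\psi(\vq)$-separated and lie in $[-\|F_\vq\|,\|F_\vq\|]$. Since $\psi(\vq)\le\|F_\vq\|$, this gives $\psi(\vq)\nu(\vq)\le3\|F_\vq\|$. Now apply Theorem \ref{general} with $s=1$ and with $\eps/2$ in place of $\eps$.
\end{proof}

\section{Further remarks and open questions}

\subsection{}
Finite sequences are not the object of this paper, but they provide a check on the exponents in Theorem \ref{general}. Take the sequence $(1,\vf)$, where $\vf:U\to\R^n$ is analytic, and let $K$ be a ball. Suppose that $\omega\ge n$ and that $\|F_\vw\|\gg\|\vw\|^{-\omega}$ for all nonzero integer $\vw$. Write $H=\|\vq\|$ and $\eta=\|F_\vq\|\ll H$. The body $\{\|\vw\|\le H,\ \|F_\vw\|\le\eta\}$, scaled by a small multiple of $(\eta H^\omega)^{-1/(\omega+1)}$, contains no nonzero integer point. By \eqref{dilate}, $\nu(\vq)\ll\eta H^\omega$, and hence
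$$
\|F_\vq\|\,\nu(\vq)^{-1/s}\gg H^{1-(\omega+1)/s}.
$$
So the points $\vx$ at which $\vf(\vx)$ has Diophantine exponent at least $v>\omega$ form a set of dimension at most $d-1+\frac{\omega+1}{v+1}$. For a nondegenerate map one can take $\omega=n$, and this matches the lower bound of Dickinson and Dodson \cite{DD}. For an affine subspace parametrized by a matrix $A$ one can take any $\omega>\max(n,\omega(A))$. This matches the formula proposed in \cite[\S6.2]{K1}, whose extremal case is due to Huang \cite{Hu}.

\subsection{}
We have not tried to optimize the power of the logarithm in Theorem \ref{main}. Can the last factor in \eqref{baker} be replaced by $e^{-CD}$? At complex points our bound $2s$ is presumably not sharp either. Sprind\v zuk's theorem for complex numbers suggests that it should be $s$.

\subsection{}
The loss in Theorem \ref{main} depends on the position of the last nonzero coordinate of $\vq$. For small divisor problems with infinitely many frequencies one would like it to depend essentially on the number of nonzero coordinates. Our argument does not give this, because it uses the bound $\sum\ell_i\le N$. For a similar reason it does not settle the conjecture of Gamburd, Jakobson and Sarnak \cite{GJS} that almost every pair in $\mathrm{SU}(2)$ is Diophantine. There the relevant functions form a very sparse subset of a lattice.

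\subsection{}
Analyticity was used only in \S5, to pass to polynomials and to bound the rate of vanishing. It would be interesting to find the weakest regularity under which Theorem \ref{main} survives.

\end{document}
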